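\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bE}{\breve{E}}
\newcommand{\bO}{\breve{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\fc}{\mathbf{c}}
\newcommand{\fe}{\mathbf{e}}
\newcommand{\ff}{\mathbf{f}}
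\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title[The Hasse principle over $p$-adic function fields]{The Hasse principle and the Rost invariant over function fields of $p$-adic curves, for every prime $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F$ be the function field of a curve over a finite extension of $\Q_p$.
We prove that the Rost invariant $H^1(F,G)\to H^3(F,\Q/\Z(2))$ is injective for every absolutely almost simple simply connected $F$-group $G$, with no condition on the type of $G$, on $p$, or on ramification.
This proves the conjecture of Colliot-Th\'el\`ene, Parimala and Suresh that torsors under semisimple simply connected $F$-groups satisfy the Hasse principle.
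As consequences, the Rost invariant separates the points in each fiber of the abelianization map for the central algebraic cohomology of a Galois gerbe over $F$, and a torsor under a connected reductive $F$-group is trivial once it has a zero-cycle of degree one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $O_K$, and let $F$ be the function field of a smooth projective curve over $K$.
The prime $p$ is arbitrary.
A valuation $v$ of $F$ is \emph{divisorial} if it comes from a prime divisor on a regular projective $O_K$-model of $F$; we denote the completion by $F_v$.
For a field $L$ of characteristic zero, put $H^3(L)\coloneqq H^3(L,\Q/\Z(2))$.

For a Galois gerbe $\mathcal{E}$ and a connected reductive group $G$ with central subgroup $Z$, Kang \cite{Kan26} studies the abelianization map
\[
\ab\colon H^1(\mathcal{E},Z\to G)\longrightarrow H^1_{\mathrm{ab}}(\mathcal{E},Z\to G),
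\]
which extends constructions of Borovoi and Kaletha.
Its fibers are governed by torsors under semisimple simply connected groups.
Over $p$-adic fields and number fields, such torsors are classified by the theorems of Kneser, Harder and Chernousov, and this is why the nonabelian set can be recovered there.
The field $F$ has cohomological dimension $3$, and the expected replacement for those theorems involves the Rost invariant $R_G$.
We prove it in general.

\begin{theorem}[Theorem~\ref{thm:rost}]\label{thm:A}
For every absolutely almost simple simply connected $F$-group $G$, the Rost invariant
$R_G\colon H^1(F,G)\to H^3(F)$
is injective.
\end{theorem}

The next statement is Conjecture~2 of Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS12}.

\begin{theorem}[Theorem~\ref{thm:hasse}]\label{thm:B}
For every semisimple simply connected $F$-group $G$, the map
\[
H^1(F,G)\longrightarrow\prod_{v\text{ divisorial}}H^1(F_v,G)
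\]
is injective.
\end{theorem}

The conjecture is proved in \cite{CTPS12} for quasi-split groups without factors of type $E_8$ and for groups coming from reductive $O_K$-schemes.
Classical groups were treated, under restrictions on $p$, by Hu \cite{Hu14}, Preeti \cite{Pre13}, Parimala--Preeti--Suresh \cite{PPS18} and Parimala--Suresh \cite{PS22,PS24}.
Hu \cite{Hu20} obtained cases of Rost injectivity for algebras of $p$-power degree over the completions $F_v$.
For group schemes with good reduction, see Bruneaux--Scavia \cite{BS26}.
Gille and Parimala \cite{GP} proved the companion conjecture for twisted flag varieties when $p$ does not divide the order of the automorphism group of the root system.
These works leave open the general groups of trialitarian type $D_4$ and of types $E_6$, $E_7$, $E_8$, and most groups whose Tits algebras are wildly ramified.

Now let $G$ be connected reductive.
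Write $G^{\mathrm{sc}}=\prod_j\Res_{F_j/F}G_j$ with each $G_j$ absolutely almost simple, and put $\mathcal{H}(G)\coloneqq\bigoplus_jH^3(F_j)$.
For an algebraic cocycle $(x,\nu)$ of $\mathcal{E}$ with central $\nu$, let $G_x$ be the corresponding inner form.
Let $\Theta_x\subseteq\mathcal{H}(G)$ be the image of
\[
\ker\bigl[H^1(F,Z(G^{\mathrm{sc}}))\longrightarrow H^1(F,Z(G))\bigr]
\]
under the Rost invariants of the factors of $G_x^{\mathrm{sc}}$.

\begin{theorem}[Theorem~\ref{thm:gerbe}]\label{thm:C}
For every Galois gerbe $\mathcal{E}$ over $F$, the Rost invariant induces an injection
\[
\ab^{-1}(\ab[x,\nu])\hookrightarrow\mathcal{H}(G)/\Theta_x.
\]
\end{theorem}

Corollary~\ref{cor:serre} deduces a positive answer over $F$ to Serre's question on zero-cycles of degree one.
We do not determine the image of the Rost invariant.

Here is the idea of the proof.
Let $E$ be the completion of $F$ at a valuation of rank one, possibly nondiscrete, and let $\bE$ be its maximal unramified extension.
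In the wild case, $G$ need not be quasi-split over $\bE$.
We never compute with its anisotropic kernel.
Instead, we show that a central extension of $G(\bE)$ defined by $K_2$ is generated by root groups, and we read off its structure from the relations among reflections.
The outcome is an extension of $\Gal(\bE/E)$ by a product of groups that are indexed by the nodes of an affine Dynkin diagram and permuted by Galois.
This forces the Rost kernel over $E$ to be trivial.
Together with the norm principle, the same structure controls $R$-equivalence well enough to patch the local trivializations.

Several of these ideas have earlier sources.
The use of buildings in Galois cohomology goes back to Bruhat and Tits \cite{BT87}, and Gille \cite{Gil00} related the Rost invariant to central extensions and parahoric subgroups of split groups.
The residual extensions are those of Brylinski and Deligne \cite{BD01}.
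Lemma~\ref{lem:double} is a form of the presentation by conjugation of elliptic Weyl groups \cite{Kry00}.
Theorem~\ref{thm:nondiscrete} is analogous to the separation of commuting triples by the Chern--Simons invariant \cite{BFM02}.
Patching is due to Harbater, Hartmann and Krashen \cite{HH10,HHK09}, and its relation to $R$-equivalence is developed in \cite{CTH22,GP}.

Section~\ref{sec:extension} constructs the central extension and proves the generation statement.
Sections~\ref{sec:nondiscrete} and~\ref{sec:discrete} prove that the Rost kernel is trivial over each completion.
Section~\ref{sec:R} studies $R$-equivalence at the branches of a model.
Section~\ref{sec:global} proves the three theorems above.

\section{Central extensions and root groups}\label{sec:extension}

Until Section~\ref{subsec:consequences}, $G$ is an absolutely almost simple simply connected $F$-group.
All cocycles are locally constant.
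For a connected linear group $H$ over a field $L$, we write $RH(L)$ for the normal subgroup of elements that are $R$-equivalent to $1$.
If $L$ is a complete valued field of characteristic zero, this subgroup is open, because $H$ is unirational.

\subsection{The Rost invariant}

We use three standard properties \cite{GMS03,Gil00,GM17}.
\begin{enumerate}
\item[(R1)] Under a homomorphism $G\to G'$, the invariant $R_{G'}$ pulls back to a multiple of $R_G$.
\item[(R2)] Under the twisting bijection $H^1(F,G_\xi)\to H^1(F,G)$, the invariant $R_G$ corresponds to $R_{G_\xi}+R_G(\xi)$.
\item[(R3)] For $c\in H^1(F,Z(G))$ we have $R_G(c\cdot\xi)=R_G(c)+R_G(\xi)$, and $R_G(c)$ is the cup product of $c$ with a fixed class in $H^2(F,Z(G))$.
\end{enumerate}

Let $\mathbf{E}$ be the canonical central extension of $G$ by the Zariski sheaf $\mathcal{K}_2$ \cite{BD01}.
Over a splitting field, it restricts to Steinberg's extension on each long root subgroup $\SL_2$.

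\begin{lemma}[{cf.\ \cite{Gil00}}]\label{lem:lift}
Let $L/E$ be a Galois extension of fields containing $F$.
Every cocycle of $\Gal(L/E)$ in $G(L)$ with trivial Rost invariant lifts to a cocycle in $\mathbf{E}(L)$.
\end{lemma}

\begin{proof}
We may assume that $L/E$ is finite.
Let $Y$ be the torsor defined by the cocycle.
Its Rost invariant is the obstruction to descending the canonical generator of $H^1(Y_{\bar E},\mathcal{K}_2)=\Z$ to $Y$ \cite[Appendix~B]{EKLV98}.
So this generator comes from a $\mathcal{K}_2$-torsor $\mathbf{T}$ on $Y$.
A point of $Y(L)$ identifies $(Y_L,\mathbf{T}_L)$ with $(G_L,\mathbf{E}_L)$, and therefore the action of $G_L$ lifts to an action of $\mathbf{E}_L$ on $\mathbf{T}_L$ compatible with $\mathcal{K}_2$.
Since $H^0(Y_L\times G_L,\mathcal{K}_2)=K_2(L)$, this action is unique, hence Galois equivariant.
Thus $\mathbf{T}(L)$ is an equivariant principal homogeneous set under $\mathbf{E}(L)$ lying over $Y(L)$.
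\end{proof}

\begin{lemma}\label{lem:reduction}
To prove Theorem~\ref{thm:A}, it suffices to show that $R_G$ has trivial kernel when
\begin{equation}\label{eq:standing}
\text{$G$ is isotropic or is not of type $A$.}
\end{equation}
\end{lemma}

\begin{proof}
By (R2), injectivity follows from triviality of the kernel for all $G$.
Embed $\SL_1(D)$ in $\SL_2(D)$, and embed $\SU(h)$ in $\SU(h\perp\mathbb{H})$, where $h$ is a hermitian form over $D$ and $\mathbb{H}$ is a hyperbolic plane.
Both maps on $H^1$ have trivial kernel.
In the first case, source and target equal $F^\times/\Nrd D^\times$.
In the second case, use Witt cancellation and the fact that the group of reduced norms of isometries is $\{z/\bar z\mid z\in\Nrd D^\times\}$ for every nonzero $h$ \cite[Proposition~6.1]{Mer95}.
Now apply (R1).
\end{proof}

We assume \eqref{eq:standing} from now on.

\subsection{Maximal unramified extensions}\label{subsec:fields}

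Let $v$ be a valuation of $F$ of rank one whose ring contains $O_K$.
Let $E$ be the completion, $k$ its residue field and $\Lambda\subseteq\R$ its value group.
By Abhyankar's inequality there are two possibilities.
\begin{enumerate}
\item[(I)] The field $k$ is algebraic over $\mathbb{F}_p$. Then $\Lambda$ has rational rank one, or $\Lambda\simeq\Z^2$.
\item[(II)] The valuation is divisorial. Then $k$ is a global function field or a $p$-adic field.
\end{enumerate}
Let $\bE$ be the maximal unramified extension of $E$, with valuation ring $\bO$ and residue field $k_s$.
Put $\Gamma\coloneqq\Gal(\bE/E)$.

\begin{proposition}\label{prop:serre}
\begin{enumerate}
\item We have $\cd\bE\le2$. Over finite extensions of $\bE$, period equals index for $2$-primary and $3$-primary algebras.
\item We have $H^1(\bE,G)=1$.
\item The group $G_{\bE}$ is isotropic, and all factors of its anisotropic kernel are of type $A$. If $G$ is of type $E_6$, its $\bE$-rank is at least $2$.
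\end{enumerate}
\end{proposition}

\begin{proof}
The field $\bE$ has the same absolute Galois group as the strict henselization of $F$.
The latter is algebraic over $K^{\mathrm{ur}}(t)$, so it is a $C_2$ field by Lang's theorem.
The assertions in (1) are well known for $C_2$ fields.

Except in type $E_8$, (1) implies that simply connected groups have trivial $H^1$ and that the anisotropic ones are of type $A$; see \cite[Theorems~1.2 and~2.1]{CTGP04}, which rest on \cite{BP95,Gil01}.
A group of type $E_6$ and rank one with such a kernel would have a kernel of type ${}^2A_5$, with algebra of index dividing $3$ and with split discriminant algebra.
This kernel is isotropic by \cite{BP95}, a contradiction.

It remains to show that $H^1(\bE,E_8)=1$ for the split group $E_8$.
Let $E'$ be the union of all towers of cyclic extensions of $\bE$ of degree $2$, $3$ or $5$.
Then $\cd_\ell E'\le1$ for $\ell=2,3,5$.
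This is clear if $\ell$ is not the residue characteristic.
Otherwise $E'^\times$ is $\ell$-divisible, so the completion of $E'$ is perfectoid and we may tilt.
Hence $H^1(E',E_8)=1$ \cite[Th\'eor\`eme~$4''$]{Ser95}.
Over a field of cohomological dimension at most $2$, an $E_8$-torsor split by a cyclic extension of degree $2$, $3$ or $5$ is trivial \cite[Th\'eor\`eme~11]{Gil01}.
We conclude by descending the tower.
\end{proof}

By a \emph{$2$-local field} we mean a complete discretely valued field $L$ of characteristic zero whose residue field is a local field of characteristic $p$.
We need the following parts of Kato's theory \cite{Kat79}.
There is an isomorphism $\inv\colon H^3(L)\to\Q/\Z$ that commutes with corestriction.
For a central simple $L$-algebra $D$, the character $c\mapsto\inv(c\cup D)$ of $L^\times$ has kernel $\Nrd D^\times$, and its order is the period of $D$.
The norm of a quadratic field extension of $L$ is not surjective.
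Finally, period equals index over $L$.
It suffices to check this in prime period, where it is \cite[\S4, Lemma~5]{Kat79} for wild classes and follows from local class field theory for the others.

\begin{lemma}\label{lem:KT}
Let $L$ be $\bE$ or a $2$-local field, and let $H$ be a semisimple simply connected $L$-group.
\begin{enumerate}
\item If all factors of $H$ are of type $A$, then $H(L)=RH(L)$.
\item Suppose that $H$ is absolutely almost simple and has the properties listed in Proposition~\ref{prop:serre}(3). Then $H(L)$ is generated by its root groups, and $M(L)=RM(L)$ for each Levi subgroup $M$ of $H$.
\end{enumerate}
\end{lemma}

We shall use, here and in Section~\ref{sec:R}, the norm principle of Gille and Merkurjev \cite{Mer95}.
For a homomorphism $f$ from a connected reductive $L$-group $H$ to a torus, and a finite extension $L'/L$, it states that
\begin{equation}\label{eq:norm}
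N_{L'/L}\,f(RH(L'))\subseteq f(RH(L)).
\end{equation}

\begin{proof}
(1) For $\bE$, see \cite[\S4]{CTGP04}.
Let $L$ be $2$-local; we may assume that $H$ is absolutely almost simple.

In the inner case, $H(L)/R=SK_1(D)$ for a division algebra $D$, and we adapt Wang's argument.
We may assume that $D$ has index $\ell^n$ with $\ell$ prime, and we induct on $n$.
Let $d\in D$ have reduced norm $1$.
After an extension of degree prime to $\ell$, the element $d$ lies in the centralizer $D'$ of a cyclic subfield $L'$ of degree $\ell$.
Then $\Nrd_{D'}d=\sigma(b)/b$, where $\sigma$ generates $\Gal(L'/L)$ and $b\in L'^\times$.
For $c\in L^\times$, the invariant $\inv(c\cup D')=\ell\inv(c\cup D)$ takes every value in $\ell^{1-n}\Z/\Z$.
After multiplying $b$ by such a $c$, we may therefore write $b=\Nrd_{D'}e$.
If $g\in D^\times$ induces $\sigma$ on $L'$, then $d\in[g,e]\SL_1(D')$, and induction applies.

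In the outer case, let $D$ be the algebra, $L'/L$ its center and $\tau$ its involution.
Put $H'\coloneqq\{d\in\GL_1(D)\mid\Nrd d\in\mathbb{G}_{m,L}\}$.
Then $H(L)/R\simeq H'(L)/R$ \cite{CM98}.
By the inner case, it suffices to prove that $\Nrd(RH'(L))=L^\times$, and for this we may replace $D$ by its division algebra.
We induct on the index $n$.

Suppose that $n$ is odd.
Since $D$ has trivial corestriction, each $c\in L^\times$ is a reduced norm $\Nrd d$.
Both $c^2=\Nrd(d\,\tau(d))$ and $c^n=\Nrd c$ lie in $\Nrd(RH'(L))$, so $c$ does too.

Suppose that $n$ is even.
Then $\frac n2[D]=[Q_{L'}]$ for a quaternion algebra $Q$ over $L$, whose class we may change by any element of $\Br(L'/L)$.
The group $L^\times$ is generated by the elements $c\notin N L'^\times$.
For such $c$, the class $(L'/L,c)$ is nonzero, so its cup product with some $b\in L^\times$ is nonzero.
Adding $(L'/L,b)$ to $[Q]$ if necessary, we obtain $c\cup Q=0$.
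Thus $c$ is a norm from a quadratic subfield $L_1$ of $Q$, and $L_1\ne L'$ because $Q_{L'}$ is not split.
Over $L_1L'$ the index of $D$ divides $n/2$.
We conclude by induction and \eqref{eq:norm}.

(2) By \cite{PR85}, generation by root groups reduces to the Levi subgroups of relative semisimple rank one.
By Tits's tables and our hypotheses, their isotropic factors are of type $A$, $B$, $C$, of trialitarian type $D_4$, or of type $D$ with an algebra of index at most $2$.
Type $A$ follows from (1) and \cite[Th\'eor\`eme~7.2]{Gil09}.
In the other cases the Whitehead group is trivial over every field; see \cite{Gil09}, the trialitarian case being due to Prasad.
Finally, $M(L)/R=H(L)/R$ by the big cell decomposition.
\end{proof}

\subsection{The building and the central extension}\label{subsec:building}

Fix a maximal split torus $S$ of $G_{\bE}$.
Let $r\ge1$ be its dimension and $M$ its centralizer.
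For a relative root $a$, let $U_a$ be the group of $\bE$-points of the root group, so that $U_{2a}\subseteq U_a$.
This root datum has a valuation compatible with $v$, unique up to equipollence.
For classical and quasi-split groups this is due to Bruhat and Tits \cite{BT72,BT84}.
The other cases follow from \cite{MSV14,Str14}, applied over the completion of $\bE$, where $G$ has the same rank.

Let $\mathcal{B}$ be the resulting building and $\cA$ the apartment of $S$.
The group $G(\bE)\rtimes\Gamma$ acts on $\mathcal{B}$, and stabilizers of points in $G(\bE)$ are bounded and open.
The stabilizer of $y\in\cA$ is generated by its intersections with the $U_a$ and with the normalizer of $S$.
The subgroup generated by the former intersections is transitive on the apartments through $y$, and it induces on $\cA$ the group generated by the reflections in the walls through $y$ \cite[\S\S7.1, 7.4]{BT72}.

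Define a surjection $\partial\colon K_2(\bE)\to A$ as follows.
In case (II), $A=k_s^\times$ and $\partial$ is the tame symbol.
In case (I), $\partial\{x,x'\}=v(x)\wedge v(x')$ and $A=\bigwedge^2\Lambda$, which is $0$ or $\Z$.
Pushing out $\mathbf{E}(\bE)$ gives a $\Gamma$-equivariant central extension
\[
1\longrightarrow A\longrightarrow\sG\longrightarrow G(\bE)\longrightarrow1.
\]
Put $\Pi\coloneqq\sG\rtimes\Gamma$.
A \emph{section} of $\Pi$, or of a subquotient of $\Pi$, is a splitting of the projection to $\Gamma$ that agrees with $\sigma\mapsto(1,\sigma)$ on an open subgroup.
Sections of $\Pi$ are the same as cocycles in $\sG$.
By Lemma~\ref{lem:lift} and Proposition~\ref{prop:serre}(2),
\begin{equation}\label{eq:sections}
\text{every class in $H^1(E,G)$ with trivial Rost invariant comes from a section of $\Pi$.}
\end{equation}

Let $\sN$ and $\sM$ be the setwise and pointwise stabilizers of $\cA$ in $\sG$.
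Let $\sP_y$ and $\Pi_y$ be the stabilizers of $y$ in $\sG$ and in $\Pi$, and use the same notation for facets.
The extension $\mathbf{E}$ splits uniquely over each unipotent subgroup \cite[\S11]{BD01}.
We therefore regard the $U_a$ as subgroups of $\sG$, where they again form a root datum.
We note that
\begin{equation}\label{eq:invariant}
\text{an $S(\bO)$-invariant homomorphism from $U_a\cap\sP_y$ to an abelian group is trivial.}
\end{equation}
Indeed, averaging over $a^\vee(\mu_n)$ shows that it is killed by $n^2$ for every large $n$ prime to $p$.

For $1\ne u\in U_a$, let $m(u)$ be the unique element of $U_{-a}uU_{-a}\cap\sN$.
It acts on $\cA$ as the reflection in a wall, which we call the wall of $u$.
If $m(u)=u'uu''$, then $m(u')=m(u)$; also $m(u^{-1})=m(u)^{-1}$.
Write $e(x)$ for the upper unipotent matrix in $\SL_2$ with entry $x$.

\begin{lemma}\label{lem:level}
Let $b$ be the highest relative root.
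There are a finite extension $L/\bE$ and a homomorphism $\phi\colon\Res_{L/\bE}\SL_2\to G_{\bE}$, sending the two root groups into $U_{\pm b}$, with the following property.
If $h(x)\coloneqq m(\phi e(x))\,m(\phi e(1))^{-1}$, then
\[
h(x)h(x')h(xx')^{-1}\equiv\partial\bigl(N_{L/\bE}\{x,x'\}\bigr)^{\pm1}\qquad(x,x'\in L^\times)
\]
modulo a fixed finite subgroup of $A$.
\end{lemma}

\begin{proof}
The root spaces of $\pm b$ form an absolutely simple Jordan pair in which all nonzero elements are invertible.
It is therefore the pair of a Jordan division algebra.
Let $L$ be the subfield generated by a generic element.
The Tits--Kantor--Koecher construction embeds $\mathfrak{sl}_2(L)$ in $\Lie G$, and this integrates to $\phi$.

Over a finite Galois extension $L'$ splitting $L$ and $G$, the primitive idempotents of $L\otimes L'$ have rank one, so they are long root vectors.
Thus $\phi$ becomes a product of commuting long root subgroups, indexed by the embeddings $\iota\colon L\to L'$.
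Computed in $\mathbf{E}(\bE)$, the left-hand side is then an element of $K_2(\bE)$ whose image in $K_2(L')$ is $\prod_\iota\{\iota x,\iota x'\}^{\pm1}$.
This is also the image of $N_{L/\bE}\{x,x'\}^{\pm1}$.
The kernel of $K_2(\bE)\to K_2(L')$ has finite exponent, so its image in $A$ is finite.
\end{proof}

For a wall $\alpha$, let $\sM_\alpha\subseteq\sM$ be generated by the elements $m(u)m(u')^{-1}$, where $u$ and $u'$ both have wall $\alpha$.
Let $\sM^0$ be generated by all the $\sM_\alpha$.
It is normal in the stabilizer $\Pi_{\cA}$ of $\cA$ in $\Pi$.
Put $\sW\coloneqq\sN/\sM^0$.
The image of $m(u)$ in $\sW$ is an involution $s_\alpha$ depending only on the wall $\alpha$ of $u$, and
\begin{equation}\label{eq:conj}
ws_\alpha w^{-1}=s_{w\alpha}\qquad(w\in\sW).
\end{equation}
For a set $\Sigma$ of walls, let $\sW(\Sigma)$ be generated by the $s_\alpha$ with $\alpha\in\Sigma$.
Call $\Sigma$ \emph{discrete} if it is locally finite and stable under its own reflections.

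\begin{proposition}\label{prop:generation}
\begin{enumerate}
\item The group $\sW$ is generated by the $s_\alpha$.
\item If $\Sigma$ is discrete, then $\sW(\Sigma)$ acts faithfully on $\cA$.
\item If $\Lambda$ has rational rank one, then $\sM=\sM^0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\sG'$ be the subgroup generated by the $U_a$.
It surjects onto $G(\bE)$ by Lemma~\ref{lem:KT}(2).
Since $\cd\bE\le2$, corestriction is surjective on $H^2$ with finite coefficients.
By the Merkurjev--Suslin theorem, the norm $K_2(L)\to K_2(\bE)$ is therefore surjective.
Lemma~\ref{lem:level} now shows that $A$ is the product of $A\cap\sG'$ and a finite subgroup.
This forces $A\subseteq\sG'$: in case (I) the finite subgroup is trivial, and in case (II) $A$ is divisible by its order.
So $\sG'=\sG$, and then $\sN$ is generated by the $m(u)$ \cite[6.1.2]{BT72}.

(2) By \eqref{eq:conj}, $\sW(\Sigma)$ is generated by the $s_\alpha$ for the walls of one chamber of $\Sigma$.
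Each braid relation is an instance of \eqref{eq:conj}.
Hence these generators satisfy the Coxeter presentation of the reflection group.

(3) Products of parallel reflections are translations by vectors in $X_*(S)\otimes\Lambda\otimes\Q$.
So any finite set of walls lies in a discrete one, and (3) follows from (1) and (2).
\end{proof}

\section{The Rost kernel for algebraic residue fields}\label{sec:nondiscrete}

Throughout this section we are in case (I).
Thus $\Gamma$ is procyclic and projective.
For $y\in\cA$, let $\sP_y^0$ be generated by $\sM^0$ and the groups $U_a\cap\sP_y$.
It is normal in $\Pi_y$.

Choose a maximally complete extension $E^\sharp/E$ with value group $\R$ and residue field $k$, and let $O^\sharp$ be the valuation ring of $E^\sharp\otimes_E\bE$.
A bounded subgroup of $\GL_n(\bE)$ preserves a norm, so it lies in $\GL_n(O^\sharp)$ for a suitable basis.
If the subgroup is $\Gamma$-stable, the basis can be chosen $\Gamma$-invariant.
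The ring $O^\sharp/p^N$ is a union of rings $B\otimes_{W(k)}W(\bar k)$ with $B$ finite over $W(k)/p^N$.
In particular, $\GL_n(O^\sharp/p^N)$ is a locally finite group.

\subsection{The group generated by the reflections}

\begin{lemma}\label{lem:kappa}
For $y\in\cA$ there is a homomorphism $\kappa_y\colon\sP_y\to\Q$ that is injective on $A$ and trivial on $\sP_y^0$.
\end{lemma}

\begin{proof}
Choose an embedding $G\to\SL_n$ and a linear form $\bigwedge^2_\Q\R\to\Q$ that is injective on $A$.
Steinberg's extension of $\SL_n$ pulls back to a positive multiple of $\mathbf{E}$.
Over $\SL_n(O^\sharp)$ it comes from an extension by $K_2(O^\sharp)$.
This group is generated by symbols of units, so it is killed by $v\wedge v$.
We obtain homomorphisms $\kappa_y$ that have the same injective restriction to $A$.

A bounded open subgroup of $G(\bE)$ has no nonzero homomorphism to $\Q$: its commutator subgroup is open, and therefore contains a power of each element.
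So $\kappa_y$ and $\kappa_{y'}$ agree on $\sP_y\cap\sP_{y'}$, and in particular on $\sM$.
By \eqref{eq:invariant}, $\kappa_y$ kills $U_a\cap\sP_y$.
Taking $y'$ on the wall $\alpha$, we see that $\kappa_y$ also kills $\sM_\alpha$.
\end{proof}

Put $\cW\coloneqq\Pi_{\cA}/\sM^0$, an extension of $\Gamma$ by $\sW$.

Suppose for the moment that $\Lambda=\Z\lambda_1\oplus\Z\lambda_2$.
Take the origin of $\cA$ at a special point.
The walls then have equations $a(x)=c_1\lambda_1+c_2\lambda_2$, with $c_1,c_2$ rational numbers of bounded denominator.
Let $\cA_1$ be a second copy of $X_*(S)\otimes\R$, and say that such a wall \emph{lies over} the wall $a(x)=c_1$ of $\cA_1$.
An element of $\cW$ acts on $\cA$ by $x\mapsto wx+t_1\lambda_1+t_2\lambda_2$ with $t_1,t_2$ rational, and we let it act on $\cA_1$ by $x\mapsto wx+t_1$.
Then $\sW$ acts on $\cA_1$ through an irreducible affine Weyl group $W_1$ of rank $r$.

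For a facet $\ff$ of $\cA_1$, the walls of $\cA$ lying over walls through $\ff$ form a discrete set $\Sigma_\ff$.
Write $\sW(\ff)\coloneqq\sW(\Sigma_\ff)$, and let $\cW_\ff$ be the stabilizer of $\ff$ in $\cW$.
Fix a chamber $\fc$ of $\cA_1$.
Let $\Delta$ be its set of $r+1$ vertices, and let $\ff_i$ be the panel opposite to $i\in\Delta$.
The group $\sW(\ff_i)$ is infinite dihedral.
Let $\tau_i$ be the generator of its translation subgroup whose vector $t_2$ points from $\ff_i$ towards $\fc$.

\begin{lemma}\label{lem:double}
The kernel $X$ of $\sW\to W_1$ is free abelian with basis $(\tau_i)_{i\in\Delta}$.
Thus $\cW_\fc$ is an extension of $\Gamma$ by the permutation module $\Z^\Delta$.
If $\ff$ is the face of $\fc$ spanned by a nonempty $\Gamma$-stable subset $J\subseteq\Delta$, then $\cW_\ff/\sW(\ff)$ is the pushout of this extension to $\Z^J$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:generation}(1) and \eqref{eq:conj}, the subgroups $\sW(\ff_j)$ generate $\sW$.
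An element $x\in X$ acts on $\cA$ by a translation preserving each $\Sigma_{\ff_j}$.
By \eqref{eq:conj}, it commutes with $\tau_j$, and $[x,s]\in\tau_j^{\Z}$ for each reflection $s\in\sW(\ff_j)$.
Hence the $\tau_i$ generate an abelian normal subgroup $X'$ of $\sW$.

The quotient $\sW/X'$ is generated by one involution for each $j\in\Delta$.
These satisfy the Coxeter relations of $W_1$, by Proposition~\ref{prop:generation}(2) applied to the set generated by two nonparallel walls.
Therefore $X=X'$.
The image of $X$ in the group of translations has rank $r$.
Its kernel $\sM/\sM^0$ contains $A\simeq\Z$ by Lemma~\ref{lem:kappa}.
So $X$ has rank at least $r+1$, and its $r+1$ generators form a basis.

The same argument inside $\sW(\ff)$ shows that $X\cap\sW(\ff)$ is spanned by the $\tau_i$ with $i\notin J$.
The last assertion follows, because $\sW(\ff)$ is transitive on the chambers of $\cA_1$ adjacent to $\ff$.
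\end{proof}

We return to a general $\Lambda$.
By Proposition~\ref{prop:generation}(3) and Lemma~\ref{lem:double}, the group $\sM/\sM^0$ is torsion-free and contains $A$ with finite index.
Thus $\sM^0=\sM\cap\ker\kappa_y$.
Let $\sW(y)$ be generated by the $s_\alpha$ with $y\in\alpha$, and let $\cW_y$ be the stabilizer of $y$ in $\cW$.
We obtain
\begin{equation}\label{eq:pi0}
\Pi_y/\sP_y^0=\cW_y/\sW(y).
\end{equation}
Moreover, $\sM^0$ and $\sP^0_y$ map isomorphically onto subgroups of finite index in the images of $\sM$ and $\sP_y$.
We may therefore regard them as bounded open subgroups of $M(\bE)$ and $G(\bE)$.

\subsection{Lang's theorem and conjugacy of sections}

We use the following standard fact.
If $\mathfrak{l}$ is a small $\Gamma$-stable bounded open $\bO$-submodule of a Lie algebra, then $\exp\mathfrak{l}$ is filtered by $\bO$-modules with semilinear $\Gamma$-action.
Such modules are cohomologically trivial.
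Hence cocycles with values in $\exp\mathfrak{l}$ are coboundaries, and sections modulo $\exp\mathfrak{l}$ lift.
Both statements follow by successive approximation in a finite extension of $E$.

\begin{lemma}\label{lem:lang}
\begin{enumerate}
\item Every section of $\cW$ lifts to a section of $\Pi_{\cA}$.
\item Two sections of $\Pi_y$ that agree modulo $\sP_y^0$ are conjugate.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inverse image of the section is an extension $\Pi'$ of $\Gamma$ by $\sM^0$.
It normalizes an open subgroup $\sM'=\exp\mathfrak{l}$ of $\sM^0$.
Since $\sM^0/\sM'$ is locally finite, a lift of a topological generator of $\Gamma$ lies in a profinite subgroup of $\Pi'/\sM'$.
As $\Gamma$ is projective, $\Pi'/\sM'$ has a section, and this lifts to $\Pi'$.

(2) We first show that $\sP_y^0$ is generated by irreducible families through $1$.
For $u\in U_a$ and $z\in\bO$, put $z\cdot u\coloneqq a^\vee(z)\,u\,a^\vee(z)^{-1}$.
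This is polynomial in $z$ and joins $1$ to $u$.
Now let $u,u'\in U_a$ have the same wall $\alpha$, and put $u(z,z')\coloneqq(z\cdot u)(z'\cdot u')$.
Let $\delta$ be the function defining the big cell, restricted to the root group and normalized by $\delta(u)=1$.
The map $m$ is regular where $\delta\ne0$, and $\delta(x)=\chi(m(x)m(u)^{-1})$ for a character $\chi$ of $M$ that is nontrivial on $a^\vee$.
So the polynomial $\delta(u(z,z'))$ is integral on $\bO^2$, and its value is a unit exactly when $u(z,z')$ has wall $\alpha$.
On this locus, $m(u(z,z'))\,m(u')^{-1}$ lies in $\sM_\alpha$, and it joins $1$ to $m(u)m(u')^{-1}$.

Let $\Gamma$ act through the first section, and embed $\sP_y^0$ equivariantly in $\GL_n(O^\sharp)$.
The matrix entries of each family are polynomials divided by a power of $\delta$.
The numerators have integral coefficients, because $\bar k$ is infinite.
Take Teichm\"uller values for the parameters and reduce modulo $p^N$.
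Each family becomes a morphism from an irreducible perfect variety to one of the perfect algebraic $k$-groups $\GL_n(B\otimes W(\bar k))$.
Finitely many families and their $\Gamma$-conjugates generate a connected algebraic subgroup, all of whose $\bar k$-points come from $\sP_y^0$.
The cocycle comparing the two sections takes finitely many values.
By the Lang--Steinberg theorem, it is therefore cohomologous to a cocycle congruent to $1$ modulo $p^N$.
For large $N$, such a cocycle is a coboundary.
\end{proof}

\begin{theorem}\label{thm:nondiscrete}
In case (I), the map $R_G\colon H^1(E,G)\to H^3(E)$ has trivial kernel.
\end{theorem}

\begin{proof}
By \eqref{eq:sections}, it suffices to show that all sections of $\Pi$ are conjugate.
A section has finite orbits on $\mathcal{B}$ and is topologically cyclic.
It therefore fixes a point $y$, even if $\mathcal{B}$ is not complete \cite{Str11}.
After conjugation, we may assume that $y\in\cA$.
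Its image in \eqref{eq:pi0} lifts to $\cW_y$, since the stabilizer of a Weyl chamber of $\sW(y)$ is a complement to $\sW(y)$.
By Lemma~\ref{lem:lang}, every section of $\Pi$ is thus conjugate to a lift of a section of $\cW$.

A section of $\cW$ fixes a point of $\cA$, so all its lifts are conjugate.
For sections $s,s'$ of $\cW$, write $s\sim s'$ if their lifts are conjugate.
We claim:
\begin{equation}\label{eq:move}
\text{if $\Sigma$ is discrete and stable under $s$, and $s'\equiv s\bmod\sW(\Sigma)$, then $s\sim s'$.}
\end{equation}
Choose a fixed point $y$ of $s$ and a chamber of $\Sigma$ whose closure contains $y$.
For each $\sigma$, there is a unique element of $\sW(\Sigma)$ whose product with $s(\sigma)$ stabilizes this chamber, and this element lies in $\sW(y)$.
The products form a section, which is equivalent to $s$ by Lemma~\ref{lem:lang}(2).
Modify $s'$ in the same way, and conjugate by $\sW(\Sigma)$ so that the two chambers coincide.
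The two sections are then equal, which proves \eqref{eq:move}.

Let $s$ and $s'$ be arbitrary.
If $\Lambda$ has rational rank one, the finitely many elements $s'(\sigma)s(\sigma)^{-1}$ lie in $\sW(\Sigma)$ for some $s$-stable discrete $\Sigma$, and we are done.

Suppose that $\Lambda\simeq\Z^2$.
After conjugation, $s$ and $s'$ stabilize faces $\ff$ and $\ff'$ of $\fc\subseteq\cA_1$, spanned by subsets $J$ and $J'$.
By Lemma~\ref{lem:double}, the pushouts of $\cW_\fc$ to $\Z^J$ and to $\Z^{J'}$ split.
Hence the pushout to $\Z^{J\cup J'}$ splits.
Let $\fe$ be the face spanned by $J\cup J'$.
The splitting lifts to a section $s''$ of $\cW_\fe$, through the stabilizer of a chamber of $\Sigma_\fe$.
This section stabilizes both $\ff$ and $\ff'$.
Since $H^1(\Gamma,\Z^J)=0$, a conjugate of $s''$ is congruent to $s$ modulo $\sW(\ff)$.
So $s''\sim s$ by \eqref{eq:move}, and likewise $s''\sim s'$.
\end{proof}

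\section{The Rost kernel for divisorial valuations}\label{sec:discrete}

We are now in case (II).
If $k$ has characteristic $p$, then $[k:k^p]=p$.
If $k$ has characteristic zero, read $p=1$ throughout this section.
By Proposition~\ref{prop:generation}, $\sG$ acts on $\mathcal{B}$ preserving types, and it has an affine Tits system.

\subsection{Special fibers}

Let $\ff$ be a facet of $\cA$.
The stabilizer of a vertex is a bounded maximal subgroup of $G(\bE)$, hence the stabilizer of a lattice in a faithful representation.
Schematic closure and group smoothening \cite[\S7.1]{BLR90} therefore give a smooth affine $\bO$-model $\cG_\ff$ whose group of $\bO$-points is the stabilizer of $\ff$.
It is unique by \cite[1.7]{BT84}.

The torus $S$ extends to a split subtorus of $\cG_\ff$.
Its special fiber is a maximal torus, because tori lift.
Its centralizer and its root groups are smooth, and the special fibers of the root groups are split unipotent \cite[\S2.1]{CGP15}.
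The centralizer is a model of $M$ that does not depend on $\ff$.

The construction of \cite[12.11]{BD01} gives a central extension $\tilde\cG_\ff$ of the special fiber of $\cG_\ff$ by $\Gm$, whose pullback to $\cG_\ff(\bO)$ is $\sP_\ff$.
The local triviality assumed there follows from the Gersten resolution of $\mathcal{K}_2$ on smooth schemes over a discrete valuation ring \cite{Blo86}.
Let $\tilde S\subseteq\tilde\cG_\ff$ be the torus above the special fiber of $S$.
Let $L_\ff$ be the quotient of $\tilde\cG_\ff$ by its largest \emph{split} unipotent normal subgroup.
Put $\sL_\ff\coloneqq L_\ff(k_s)$, and let $\sP_\ff^+$ be the kernel of the surjection $\sP_\ff\to\sL_\ff$.

\begin{lemma}\label{lem:fiber}
\begin{enumerate}
\item The group $\sM^+\coloneqq\sM\cap\sP_\ff^+$ does not depend on $\ff$. Put $C\coloneqq\sM/\sM^+$.
\item There are a canonical group $H_\ff=\prod_j\Res_{k_j/k_s}H_j$, with $k_j/k_s$ finite and $H_j$ semisimple and simply connected, and a canonical homomorphism $H_\ff(k_s)\to\sL_\ff$. This homomorphism has central kernel and maps root groups bijectively onto root groups. Its image is normal and, together with $C$, generates $\sL_\ff$.
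\item The group $\sP_\ff^+$ is generated by $\sM^+$ and the elements of the groups $U_a\cap\sP_\ff$ whose wall does not contain $\ff$. The link of $\ff$ is the spherical building of $H_\ff$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the unipotent radical of $L_\ff^\circ$.
It is wound, and $L_\ff^\circ/V$ is pseudo-reductive.

(1) The centralizer of $\tilde S$ in a split unipotent group is split.
The Cartan subgroup of $L_\ff^\circ$ has no nontrivial split unipotent subgroup, since this holds for $V$ and for the Cartan subgroup of $L_\ff^\circ/V$.
So $\sM^+$ is the inverse image of the largest split unipotent normal subgroup of the centralizer of $\tilde S$.
That centralizer is independent of $\ff$.

(2) For $L_\ff^\circ/V$, the homomorphism comes from the classification of pseudo-reductive groups \cite[Theorem~10.2.1]{CGP15}.
Since $[k:k^p]\le p$, the exotic and non-reduced factors may be replaced by Weil restrictions of simply connected groups with the same points over separable algebraic extensions.
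This replacement respects maximal tori and parabolic subgroups \cite[\S\S7.3, 9.9, 11.4]{CGP15}.

The group $V$ is centralized by tori \cite[B.4.4]{CGP15}, hence by the root groups.
So the subgroup of $\sL_\ff$ generated by the root groups pulls back to a central extension of $H_\ff(k_s)$ by a group of $p$-power exponent.
By Matsumoto's theorem, the Schur multiplier of a simple factor is $K_2(k_j)$, or its Milnor--Witt variant in the symplectic case.
Both are $p$-divisible, because $k_j$ is separably closed and $[k_j:k_j^p]\le p$.
The extension therefore splits, uniquely since $H_\ff(k_s)$ is perfect.
The splitting respects root groups, as their elements are products of commutators with $\tilde S(k_s)$.
The last assertion follows from the description of stabilizers in Section~\ref{subsec:building}.

(3) By \eqref{eq:invariant}, $U_a\cap\sP_\ff$ maps into the root group of $\tilde\cG_\ff$.
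The split radical is spanned by its centralizer of $\tilde S$ and its root groups \cite[3.3.11]{CGP15}, and the kernel of reduction lies in the big cell.
So $\sP_\ff^+$ is generated by $\sM^+$ and the groups $U_a\cap\sP_\ff^+$.
Suppose that an element $u$ of such a group had its wall through $\ff$.
Then $m(u)$ would map into a root group of $L_\ff$ while acting on $\tilde S$ by a nontrivial reflection, which is impossible.

It follows that $\sP_\ff^+\subseteq\sP_\fc$ for each chamber $\fc\subseteq\cA$ adjacent to $\ff$.
The image of $\sP_\fc$ in $\sL_\ff$ contains the Borel subgroup generated by $C$ and the positive root groups.
It cannot be a larger parabolic subgroup.
For otherwise it would contain a nontrivial Weyl element, and by smoothness of the normalizer this would lift to an element of $\sN\cap\sP_\fc=\sM$.
So $\sP_\fc$ is the inverse image of the Borel subgroup, which identifies the link.
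Finally, an element of $U_a\cap\sP_\ff$ whose wall misses $\ff$ fixes all such chambers $\fc$, so its image in $\sL_\ff$ is trivial.
\end{proof}

Fix a chamber $\fc$ of $\cA$, with vertex set $\Delta$.
For a wall $\alpha$, let $C_\alpha$ be the image of $\sM_\alpha$ in $C$.
Write $C_i$ for the group attached to the wall opposite to $i\in\Delta$, and put $C_J\coloneqq\prod_{i\in J}C_i$.

\begin{proposition}\label{prop:torus}
We have $C=\prod_{i\in\Delta}C_i$, and $C_i\simeq k_i^\times$ for a finite purely inseparable extension $k_i/k_s$.
If $\ff$ is the face of $\fc$ spanned by $J$, there is an exact sequence
\begin{equation}\label{eq:levi}
1\longrightarrow H_\ff(k_s)\longrightarrow\sL_\ff\longrightarrow C_J\longrightarrow1.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:fiber} to the panel opposite to $i$.
The group $H$ of this panel is $\Res_{k_i/k_s}\SL_2$, and $C_i$ is the image of its diagonal subgroup under a homomorphism $h_i\colon k_i^\times\to C$.
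Let $\alpha_i^\vee\in X_*(\tilde S)$ be the positive coroot of the geometric reductive quotient at this panel.
For suitable powers $q,q'$ of $p$, we have
\begin{equation}\label{eq:power}
h_i(x)^q=\alpha_i^\vee(x^{q'})\qquad(x\in k_i^\times).
\end{equation}
An element of $C$ normalizes $C_i$ and centralizes $\tilde S$.
It therefore acts trivially on $k_i^\times$, which has no $p$-torsion.
By Proposition~\ref{prop:generation}(3), the groups $C_\alpha$ generate $C$, and each is conjugate to some $C_i$.
So $C$ is commutative.

If $u$ has wall $\alpha$ and $c\in\sM$, then $c\,m(u)\,c^{-1}=m(cuc^{-1})$.
Hence $s_\alpha(c)\in cC_\alpha$.
The subgroup generated by the $C_i$ is thus stable under the simple reflections, so it contains every $C_\alpha$.
This proves that $\prod_ih_i\colon\prod_ik_i^\times\to C$ is surjective.

For injectivity, put $X\coloneqq X_*(\tilde S)[1/p]$, a module of rank $r+1$.
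Let $X'$ be the $\Z[1/p]$-span of the $\alpha_i^\vee$.
It is stable under the simple reflections, so it contains the coroot attached to every panel of $\cA$.
We show that $X'=X$.

Consider a homomorphism $\psi\colon\SL_2\to G_{\bE}$ that sends the root groups into $U_{\pm a}$ and induces $a^\vee$ on the diagonal torus.
The group $\psi(\SL_2(\bO))$ fixes the wall of $\psi e(1)$, so $\psi$ extends to the model at a panel in that wall.
Since $\SL_2$ is simply connected, the special fiber of this map lifts to the central extension, and then to the simply connected cover of the derived group of its geometric reductive quotient.
Hence the cocharacter
\[
\bar x\longmapsto m(\psi e(x))\,m(\psi e(1))^{-1}\qquad(x\in\bO^\times)
\]
lies in $X'$ and lifts $a^\vee$.
Such a $\psi$ exists for each non-multipliable root $a$, and the coroots of these roots generate $X_*(S)$.
Therefore $X'$ surjects onto $X_*(S)[1/p]$.

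Now take $\phi$ and $L$ as in Lemma~\ref{lem:level}, and let $\pi_L$ be a uniformizer of $L$.
Apply the preceding paragraph to $\psi e(x)=\phi e(x)$ and to $\psi e(x)=\phi e(\pi_Lx)$.
Up to sign, the two cocharacters differ by
\[
\bar x\longmapsto\partial\{x,N_{L/\bE}\pi_L\}=\bar x^{\pm f}\in A,
\]
where the residue degree $f$ of $L/\bE$ is a power of $p$.
So $X'$ contains the central cocharacter, and $X'=X$.

Thus $\prod_i\alpha_i^\vee\colon\Gm^\Delta\to\tilde S$ is an isogeny of $p$-power degree, and it is injective on $k_s$-points.
By \eqref{eq:power}, $\prod_ih_i$ is injective.
For the same reason, the Cartan subgroup of $H_\ff(k_s)$ maps isomorphically onto $C_{\Delta\setminus J}$.
This gives \eqref{eq:levi}.
\end{proof}

\subsection{The Galois gerbe attached to a chamber}

By Proposition~\ref{prop:torus}, we have an extension
\begin{equation}\label{eq:gerbe}
1\longrightarrow\prod_{i\in\Delta}C_i\longrightarrow\Pi_\fc/\sP_\fc^+\longrightarrow\Gamma\longrightarrow1.
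\end{equation}
The group $\Gamma$ permutes the $C_i$ and the $\alpha_i^\vee$.
Let $J\subseteq\Delta$ be nonempty and $\Gamma$-stable.
By \eqref{eq:power}, $C_J$ is the module of $k_s$-points of a product of groups $\Res_{k'/k}\Gm$, with $k'/k$ finite.
In particular, $H^1(\Gamma,C_J)=0$.
If $\ff$ is the face spanned by $J$, then the quotient of $\Pi_\ff$ by the kernel of $\sP_\ff\to C_J$ is the pushout of \eqref{eq:gerbe} to $C_J$.

A section of $\Pi_\ff$ descends $\cG_\ff$ to the valuation ring of $E$, and it descends $\tilde\cG_\ff$, $L_\ff$ and $H_\ff$ to $k$.
By the theorems of Kneser and Harder \cite{Har75}, $H^1(k,H_\ff)=1$.

\begin{theorem}\label{thm:discrete}
In case (II), the map $R_G\colon H^1(E,G)\to H^3(E)$ has trivial kernel.
\end{theorem}

\begin{proof}
By \eqref{eq:sections}, we must show that two sections $s,s'$ of $\Pi$ define the same class in $H^1(E,G)$.
By the fixed point theorem, we may assume that they stabilize faces $\ff,\ff'$ of $\fc$, spanned by $J,J'$.
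Let $\fe$ be the face spanned by $J\cup J'$.
We first show that a conjugate of $s$ stabilizes $\fe$.

Let $H$ be the $k$-form of $H_\ff$ given by $s$, and let $Q\subseteq H(k_s)$ be the parabolic subgroup corresponding to $\fe$.
The normalizer in $H(k_s)\rtimes\Gamma$ of $Q$ and of its Levi subgroup is an extension of $\Gamma$ by that Levi subgroup.
Its pushout to the abelianization $C_{J'\setminus J}$ is the corresponding pushout of \eqref{eq:gerbe}, which is split by $s'$.
The inverse image of a splitting is a gerbe banded by the derived group of the Levi subgroup.
That group is a product of Weil restrictions of simply connected groups.
Over local and global fields, such gerbes are neutral by a theorem of Douai; see \cite[\S5]{GA12}.
Hence some cocycle in $H(k_s)$ makes $Q$ stable under $\Gamma$.
This cocycle is a coboundary, so a conjugate of $s$ stabilizes $\fe$.

The same holds for $s'$, so we may assume that both sections stabilize $\fe$.
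They differ by a cocycle in $\sP_\fe$.
By \eqref{eq:levi}, $H^1(k,L_\fe)=1$.
The kernel of $\tilde\cG_\fe\to L_\fe$ is split unipotent, so $H^1(k,\tilde\cG_\fe)=1$.
The cocycle therefore defines a $\cG_\fe$-torsor with trivial special fiber, and this torsor is trivial by Hensel's lemma.
\end{proof}

\section{\texorpdfstring{$R$}{R}-equivalence at the branches}\label{sec:R}

Let $\mathcal{X}$ be a regular projective model of $F$ whose reduced special fiber has strict normal crossings.
Let $E=F_\eta$ be the completion at the generic point $\eta$ of a component of the special fiber.
The places $w$ of its residue field $k$ correspond to the closed points of this component.
Let $k_w$ be the \emph{henselization} of $k$ at $w$, let $\Gamma_w\subseteq\Gamma$ be its Galois group, and put $E_w\coloneqq\bE^{\Gamma_w}$.
The field $E_w$ embeds in the branch field $\hat E_w$, that is, the $2$-local field obtained by completing first at the closed point and then along the component.
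Put
\[
R_w\coloneqq G(E_w)\cap RG(\hat E_w).
\]
This is an open normal subgroup of $G(E_w)$.

\begin{theorem}\label{thm:approx}
We have $R_w=G(E_w)$ for almost all $w$, and the map
\[
G(E)\longrightarrow\prod_wG(E_w)/R_w
\]
is surjective.
\end{theorem}

\subsection{Norms in the centralizer}

Fix $w$.
For a finite separable extension $l/k_w$, write $\Gamma_l$ for its Galois group, and write $E_l$ and $\hat E_l$ for the corresponding unramified extensions of $E_w$ and $\hat E_w$.

Let $\ff$ be a $\Gamma_w$-stable facet.
Each maximal $k_w$-torus of $L_\ff$ lifts to a maximal $\bE$-split torus $S$ that is defined over $E_w$ and whose apartment contains $\ff$.
For such an $S$, we use the notation $M$, $\sM$, $\sM^+$, $C$ of Section~\ref{sec:discrete}.
Let $\mathcal{R}(l)\subseteq C^{\Gamma_l}$ consist of the classes of those elements of $\sM^{\Gamma_l}$ that map into $RM(\hat E_l)$.

If $l$ splits $S$, then $M(\hat E_l)=RM(\hat E_l)$ by Proposition~\ref{prop:serre}(3) and Lemma~\ref{lem:KT}(2).
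Moreover,
\begin{equation}\label{eq:root}
C_\alpha^{\Gamma_l}\subseteq\mathcal{R}(l)\quad\text{if $\Gamma_l$ stabilizes a half-apartment with wall $\alpha$.}
\end{equation}
Indeed, in this case the root group $U_a$ is defined over $E_l$.
Each element of $C_\alpha^{\Gamma_l}$ is represented by $m(u)m(u')^{-1}$ with $u,u'\in U_a^{\Gamma_l}$, and $u\mapsto m(u)m(u')^{-1}$ is a rational map from an affine space to $M$.

\begin{lemma}\label{lem:norms}
Let $m\in\sM^{\Gamma_w}$.
If the class of $m$ in $C$ lies in $N_{l/k_w}\mathcal{R}(l)$ for some $l$, then $m$ maps into $R_w$.
\end{lemma}

\begin{proof}
Let $B$ be the quotient of $\sM$ by a deep congruence subgroup contained in $\sM^+$.
By \eqref{eq:power}, the centralizer of $\tilde S$ in $\tilde\cG_\ff$ is an extension of a unipotent group by $\tilde S$.
Hence $B$ is nilpotent, and $[B,B]$ has $p$-power exponent.
We claim that
\begin{equation}\label{eq:acyclic}
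H^1(\Gamma_{l'},[B,B])=1\qquad\text{for all finite separable $l'/k_w$.}
\end{equation}

Call a $p$-primary module \emph{acyclic} if its $H^1$ vanishes on all open subgroups of $\Gamma_w$.
Since $\cd_p\Gamma_w\le1$, acyclicity passes to quotients and extensions, and it can be checked after restriction to an open subgroup.
Acyclic modules are cohomologically trivial.

For any module $N$, the module $k_s\otimes N$ is acyclic.
Put $\Omega\coloneqq k_s^\times/k_s^{\times p}$.
Then $\Omega\otimes\Omega\otimes N$ is also acyclic.
Indeed, its $H^1$ is generated by corestrictions of classes $\beta\cup a\cup n$, where $\beta\in H^1(l',\Omega)=\Br(l')[p]$, $a\in l'^\times$ and $n\in N^{\Gamma_{l'}}$.
The group $l'^\times$ is generated by norms from separable extensions of degree $p$, and each of these extensions splits $\beta$.
So the classes vanish by the projection formula.

Over an open subgroup, $B^{\ab}/p$ is filtered by quotients of $k_s$ and of $\Omega$, by Proposition~\ref{prop:torus}.
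The lower central series filters $[B,B]$ by quotients of tensor powers $(B^{\ab})^{\otimes j}$ with $j\ge2$.
These quotients have $p$-power exponent, so they are acyclic.
This proves \eqref{eq:acyclic}.

Choose $m_1\in\sM^{\Gamma_l}$ mapping into $RM(\hat E_l)$ such that $m$ and the norm of $m_1$ have the same class in $C$.
Let $l'$ split $S$.
The kernel of $B^{\ab}\to C$ is acyclic, so each of its $\Gamma_w$-invariants is a norm from $l'$.
By \eqref{eq:acyclic} and Hensel's lemma, there is therefore $m_2\in\sM^{\Gamma_{l'}}$ such that
\[
m=N_{l/k_w}(m_1)\,N_{l'/k_w}(m_2)\quad\text{in }B^{\ab}.
\]
Let $f$ be the map from $M$ to the torus $M/M^{\mathrm{der}}$.
Then $f(m)$ is the product of the norms of $f(m_1)$ and $f(m_2)$ and of an element that we can make arbitrarily close to $1$.
The subgroup $f(RM(\hat E_w))$ is open, so it contains $f(m)$ by \eqref{eq:norm}.
All factors of $M^{\mathrm{der}}$ are of type $A$, so $M^{\mathrm{der}}(\hat E_w)$ is $R$-trivial by Lemma~\ref{lem:KT}(1).
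The lemma follows.
\end{proof}

\subsection{Approximation}

\begin{lemma}\label{lem:kernel}
Let $\ff$ be a $\Gamma_w$-stable facet of type $J$.
The map $\sP_\ff^{\Gamma_w}\to G(E_w)/R_w$ factors through the surjection $\sP_\ff^{\Gamma_w}\to C_J^{\Gamma_w}$.
The induced map on $C_J^{\Gamma_w}$ has $w$-adically open kernel, and it is trivial if $\ff$ is a chamber.
\end{lemma}

\begin{proof}
We first treat $(\sP_\ff^+)^{\Gamma_w}$.
Choose $S$ as above.
Let $s$ be an integral point of $S$ over $E_w$ that is a norm from a splitting field, and whose reduction lies in the kernel of no root.
Then $s\in R_w$.
Every rational point of the split radical of $\tilde\cG_\ff$ has the form $[h,s]\,t$, where $h$ and $t$ are rational and $t$ centralizes $s$ \cite[9.3]{Bor91}.
The same decomposition holds in the congruence quotients, on which $s$ acts semisimply.
The commutators lift to $R_w$ by normality.
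The elements $t$ lift to $(\sM^+)^{\Gamma_w}$, which maps into $R_w$ by Lemma~\ref{lem:norms}.
Since $R_w$ is open, the map factors through $L_\ff(k_w)$.

By \eqref{eq:root} and Lemma~\ref{lem:norms}, the kernel in $L_\ff(k_w)$ contains the norm of every value of every coroot, for every maximal torus of $H_\ff$.
An isotropic simple factor of $H_\ff(k_w)$ has no proper noncentral normal subgroup, so it lies in the kernel.
An anisotropic factor is $\SL_1(D)$ for a division algebra $D$ \cite{BT87}.
It is generated by the norm-one elements of its unramified maximal subfields, because an element whose residue generates the residue field of $D$ lies in such a subfield.
By Hilbert's theorem~90, these elements have the form $x/\sigma(x)$, so they are norms of values of coroots.
Thus the kernel contains $H_\ff(k_w)$, and the map factors through $C_J^{\Gamma_w}$.

The kernel in $C_J^{\Gamma_w}$ contains the norms from a separable field splitting $S$, so it is open.
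If $\ff$ is a chamber, $C^{\Gamma_w}$ is generated by the norms of the groups $C_i^{\Gamma_l}$, where $\Gamma_l$ is the stabilizer of $i$.
These lie in the kernel by \eqref{eq:root} and Lemma~\ref{lem:norms}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Two maximal $\Gamma_w$-stable facets with a common stable face $\fe$ correspond to minimal parabolic $k_w$-subgroups of $H_\fe$.
So they are conjugate under $H_\fe(k_w)$, and hence under $R_w$ by Lemma~\ref{lem:kernel}.
A geodesic between two $\Gamma_w$-fixed points passes through a finite chain of incident stable facets.
It follows that $R_w$ is transitive on the maximal stable facets.

Choose a $\Gamma$-stable facet $\ff$, of type $J$.
By the preceding paragraph, $\sP_\ff^{\Gamma_w}$ surjects onto $G(E_w)/R_w$ for every $w$.
For almost all $w$, the group $H_\ff$ is quasi-split over $k_w$, so there is a $\Gamma_w$-stable chamber.
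Applying the same argument and Lemma~\ref{lem:kernel} to this chamber gives $R_w=G(E_w)$.

Since $H^1(k,H_\ff)=1$, the map $\sP_\ff^\Gamma\to C_J^\Gamma$ is surjective.
The group $C_J^\Gamma$ is a product of multiplicative groups of global fields, so it is dense in any finite product of the groups $C_J^{\Gamma_w}$.
Lemma~\ref{lem:kernel} completes the proof.
\end{proof}

\section{Theorems over function fields}\label{sec:global}

\subsection{Patching}

We use the notation of \cite{HH10,HHK15}.
For a closed point $P$ of a model $\mathcal{X}$, let $F_P$ and $F_P^h$ be the fraction fields of the completed and of the henselized local ring.
Let $\mathcal{P}$ be a finite set of closed points that contains the nodes of the special fiber and meets every component.
Each component $U$ of its complement in the special fiber has a field $F_U$.
Each branch $\wp$ at $P\in\mathcal{P}$ along $U$ has a field $F_\wp\supseteq F_P,F_U$; these are the fields $\hat E_w$ of Section~\ref{sec:R}.
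We need three facts.
\begin{enumerate}
\item[(P1)] The field $F$ is the inverse limit of the fields $F_P$, $F_U$, $F_\wp$ \cite[Proposition~6.3]{HH10}.
\item[(P2)] The set $\prod_UG(F_U)\cdot\prod_PG(F_P)$ contains a neighborhood of $1$ in $\prod_\wp G(F_\wp)$ \cite[\S\S3--4]{GP}.
\item[(P3)] As $U$ shrinks to its generic point $\eta$, the union of the $F_U$ is a dense henselian subfield of $F_\eta$ \cite[Lemma~3.2.1]{HHK14}.
\end{enumerate}

\begin{lemma}\label{lem:patching}
Let $Y$ be a $G$-torsor over $F$ with points $y_P\in Y(F_P)$ and $y_U\in Y(F_U)$.
Write $y_P=y_Ug_\wp$.
If $g_\wp\in RG(F_\wp)$ for all $\wp$, then $Y(F)\ne\emptyset$.
\end{lemma}

\begin{proof}
Suppose first that $(g_\wp)$ lies in the closure of $\prod_PG(F_P)$.
By (P2), we can write $g_\wp=g_Ug_P$.
The points $y_Pg_P^{-1}$ and $y_Ug_U$ then agree, and they define an $F$-point by (P1).
We reduce to this case by blowing up.

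Let $s,t$ be parameters at $P$ with $\wp=(t)$.
Blow up $P$, and then repeatedly blow up the point above it on the strict transform of $\wp$.
After $n$ steps we obtain a node $P_n$ with parameters $s$ and $t/s^n$.
Its branch along the strict transform again has field $F_\wp$; call its other branch $\wp'$.
The union of the $F_{P_n}$ is dense in $F_\wp$.
It is also henselian, by Newton's method, since $t/s^m$ lies in the maximal ideal at $P_n$ for $n>m$.

Choose a rational map $\psi\colon\mathbb{A}^N\dashrightarrow G$ over $F$ that is smooth at $0$, with $\psi(0)=1$.
There is a rational curve over $F_\wp$ joining $1$ to $g_\wp$.
By Greenberg's approximation theorem, for large $n$ we can approximate it by a curve $\gamma\colon\mathbb{A}^1\dashrightarrow G$ over $F_{P_n}$ such that
\[
\gamma(0)=1,\qquad g_\wp=\psi(z)\gamma(1)\quad\text{for some }z\in F_\wp^N.
\]
Take $F_{P_n}$-points of $\mathbb{A}^{N+1}$ close to $(z,1)$ at $\wp$ and close to $(0,0)$ at $\wp'$.
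They show that $(g_\wp,1)$ lies in the closure of $G(F_{P_n})$ in $G(F_\wp)\times G(F_{\wp'})$.

Do this for each branch, and take the new nodes as the new set $\mathcal{P}$.
All new patches over $P$ have fields containing $F_P$, and we use the point $y_P$ on them.
All new transition elements are then $1$, so we are in the first case.
\end{proof}

\begin{theorem}\label{thm:rost}
The Rost invariant $H^1(F,G)\to H^3(F)$ is injective.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:reduction}, it suffices to find an $F$-point on a torsor $Y$ with trivial Rost invariant, assuming \eqref{eq:standing}.
By Theorems~\ref{thm:nondiscrete} and~\ref{thm:discrete}, $Y$ has a point over every completion considered in Section~\ref{subsec:fields}.
Since $Y$ is smooth, it also has a point over each of the corresponding henselizations.

As in \cite{HHKP21}, we deduce that there is a model on which $Y(F_P^h)\ne\emptyset$ for all closed points $P$.
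On any model, this holds for all but finitely many $P$, by (P3), the inclusions $F_U\subseteq F_P$ for $P\in U$, and Artin approximation.
Blow up the exceptional points and repeat.
If the process never stops, there is an infinite chain of exceptional points, each lying over the previous one.
The union of their local rings is a valuation ring of $F$, and $Y$ has no point over the fraction field of its henselization.
But that field contains the henselization of $F$ at the coarsening of rank one, a contradiction.

Fix such a model, with strict normal crossings, and choose points $y_P\in Y(F_P^h)$.
For each generic point $\eta$ of the special fiber, choose $y_\eta\in Y(F_\eta)$.
If $P$ corresponds to the place $w$ of the residue field of $\eta$, then $F_P^h\subseteq E_w$, and so $y_P\in y_\eta G(E_w)$.
By Theorem~\ref{thm:approx}, we can change $y_\eta$ so that $y_P\in y_\eta R_w$ for all $w$.
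Only finitely many of these conditions are nontrivial, and each is open.
By (P3), we may therefore assume that $y_\eta\in Y(F_U)$ for an open subset $U$ of the component.
Lemma~\ref{lem:patching} now gives an $F$-point.
\end{proof}

\subsection{The Hasse principle and Galois gerbes}\label{subsec:consequences}

\begin{theorem}\label{thm:hasse}
For a semisimple simply connected $F$-group $G$, the map $H^1(F,G)\to\prod_vH^1(F_v,G)$ is injective, where $v$ runs over the divisorial valuations.
\end{theorem}

\begin{proof}
A finite extension of $F$ is again the function field of a $p$-adic curve.
By Shapiro's lemma, we may therefore assume that $G$ is absolutely almost simple.
The map $H^3(F)\to\prod_vH^3(F_v)$ is injective, including on the $p$-primary part, by Kato's theorem \cite[Proposition~5.2]{Kat86}; see also \cite[\S5]{CTPS12}.
Now apply Theorem~\ref{thm:rost}.
\end{proof}

Let $G$ now be connected reductive, with natural map $\rho\colon G^{\mathrm{sc}}\to G$.
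We use the notation of the introduction.
Let $R_x\colon H^1(F,G_x^{\mathrm{sc}})\to\mathcal{H}(G)$ be the product of the Rost invariants of the factors.
It is injective by Theorem~\ref{thm:rost}, and $\Theta_x$ is a subgroup by (R3).

\begin{theorem}\label{thm:gerbe}
For $(x,\nu)\in Z^1(\mathcal{E},Z\to G)$, the rule $[\rho(a)\cdot x,\nu]\mapsto R_x(a)$ defines an injection
\[
\ab^{-1}(\ab[x,\nu])\hookrightarrow\mathcal{H}(G)/\Theta_x.
\]
\end{theorem}

\begin{proof}
Twisting by $x$ identifies the fiber with the image of $H^1(F,G_x^{\mathrm{sc}})$ in $H^1(F,G_x)$ \cite[Section~2.3]{Kan26}.
We have $G(\bar F)=Z(G)(\bar F)\,\rho(G^{\mathrm{sc}}(\bar F))$.
So two classes $a,a'$ have the same image if and only if $a'=c\cdot a$ for some $c\in H^1(F,Z(G^{\mathrm{sc}}))$ with trivial image in $H^1(F,Z(G))$.
By (R3) and the injectivity of $R_x$, this is equivalent to $R_x(a')-R_x(a)\in\Theta_x$.
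\end{proof}

\begin{corollary}\label{cor:serre}
Let $G$ be a connected reductive $F$-group.
A $G$-torsor that becomes trivial over finite extensions of $F$ whose degrees have greatest common divisor $1$ is trivial.
\end{corollary}

\begin{proof}
By restriction and corestriction, the torsor has trivial class in $H^1_{\mathrm{ab}}(F,G)$.
Theorem~\ref{thm:gerbe}, applied to $\mathcal{E}=\Gal(\bar F/F)$ and $x=1$, assigns to it an element of $\mathcal{H}(G)/\Theta_1$.
By the cup product formula in (R3), the subgroups $\Theta_1$ are compatible with corestriction.
This element is therefore killed by each of the degrees, so it is zero and the torsor is trivial.
\end{proof}

\end{document}
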